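\documentclass{elsarticle}
\usepackage{amssymb,amsbsy,amsmath,amsthm}

\def\matroid{\mathcal{M}}
\def\rk{\mathop{\mathrm{rk}}\nolimits}
\def\Zt{\widetilde{Z}}
\def\boldgamma{\boldsymbol{\gamma}}
\def\one{\boldsymbol{1}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\gen{\mathcal{L}}
\def\grid{\mathcal{G}}
\def\BIS{\textsc{\#BIS}}
\def\WE{\textsc{WE}}
\def\binTutte{\textsc{Binary}\allowbreak\textsc{Matroid}\allowbreak\textsc{Tutte}}
\def\NC{\mathrm{NC}}
\def\RNC{\mathrm{RNC}}
\def\gftwo{\mathrm{GF}(2)}
\let\epsilon=\varepsilon

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Parallel sampling from the Potts model on a matroid and other log-supermodular distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask how much parallel time it takes to turn an approximate counting algorithm into a sampler. For general distributions on $n$ bits, the best known reductions use about $\sqrt n$ rounds of queries. Polylogarithmic bounds have required assumptions that limit correlations and so exclude phase coexistence. We show that, for every log-supermodular distribution, $O(\log^8(n/\epsilon))$ rounds of queries for approximate marginals under external fields suffice to sample within total variation distance~$\epsilon$. No restriction is placed on the strength or the structure of the interactions. The result covers the random-cluster model on any matroid throughout the ferromagnetic region $q\geq1$. It follows that sampling this model on a binary matroid is $\RNC$-reducible to approximating the Tutte polynomial at the same point, and likewise for sampling codewords and approximating the weight enumerator. We also obtain an unconditional $\RNC$ sampler for the ferromagnetic Ising model on planar graphs, at every temperature.
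\end{abstract}

\begin{keyword}Tutte polynomial of a matroid\sep weight enumerator\sep log-supermodular distribution\sep parallel sampling.
\end{keyword}

\maketitle

\section{Introduction}

Let $\matroid$ be a matroid with ground set~$E$ and rank function~$\rk$. In the notation of Sokal~\cite{Sokal}, its multivariate Tutte polynomial is
\begin{equation}\label{eq:tutte}
\Zt(\matroid;q,\boldgamma)=\sum_{A\subseteq E}q^{-\rk(A)}\prod_{e\in A}\gamma_e .
\end{equation}
When $q$ and the weights $\gamma_e$ are positive, normalising the terms of~(\ref{eq:tutte}) gives a probability distribution on the subsets of~$E$, the \emph{random-cluster distribution}. We are concerned with the ferromagnetic region $q\geq1$. For graphs and integer~$q$, this distribution represents the ferromagnetic Potts model. For binary matroids and $q=2$, it represents the distribution on a linear code in which a word of weight~$k$ has probability proportional to $\lambda^k$, where $0<\lambda<1$.

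Jerrum and Sinclair~\cite{JS93} gave a fully polynomial randomised approximation scheme (FPRAS) for~(\ref{eq:tutte}) on graphs at $q=2$. Goldberg and Jerrum showed that approximation is as hard as $\BIS$, the problem of counting independent sets in bipartite graphs, both on graphs when $q>2$~\cite{GJPotts} and on binary matroids when $q=2$~\cite{GJ}. All of these problems are sums of log-supermodular weights. Liu and Yin~\cite{LiuYin} recently showed that such sums over $n$ variables can be approximated in time $\exp(\widetilde O(n^{1/3}))$. The main question left by this work is whether $\BIS$, or the weight enumerator, has an FPRAS\null. We do not settle that question. Our subject is another basic question about the same class, the relationship between counting and sampling.

Counting and sampling are polynomial-time equivalent for self-reducible problems~\cite{JVV}. The reduction from counting to sampling can be run in parallel; see~\cite{HKLYZ}. The reduction in the other direction fixes one variable at a time, so it needs $n$ rounds of queries. Anari, Gao and Rubinstein~\cite{AGR} reduced this to $\widetilde O(n^{2/3})$ rounds, and the bound has since been improved to $\widetilde O(n^{1/2})$~\cite{Autospec}. They also proved that, for general distributions, $\widetilde\Omega(n^{1/3})$ rounds of polynomially many conditional-marginal queries are necessary. Polylogarithmically many rounds suffice, given queries with external fields, if the distribution is stable under changes of the field~\cite{AHLVXY}, or if its covariance matrix has bounded norm under every field~\cite{ACV}.

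Ferromagnets need not satisfy these hypotheses. Where two phases coexist, the norm of the covariance matrix can be of order~$n$, and coexistence is exactly what drives the hardness result of~\cite{GJPotts}. The known $\RNC$ samplers for the Ising model~\cite{CGZZ} assume either weak interactions or an external field bounded away from zero.

We show in Theorem~\ref{thm:main} that log-supermodularity alone gives a reduction with polylogarithmically many rounds. Section~\ref{sec:matroid} applies this to the Tutte polynomial and the weight enumerator, using the series and parallel extensions of~\cite{GJ}. In Section~\ref{sec:planar} the oracle is replaced by a Pfaffian computation. This gives an $\RNC$ sampler for the planar ferromagnetic Ising model with arbitrary couplings, including critical ones. We are not aware of an earlier such sampler.

The algorithm simulates Eldan's stochastic localisation~\cite{Eldan}, as do those of \cite{EMS,AHLVXY,ACV}. In this process one watches the unknown configuration through Gaussian noise until it is determined. Like~\cite{ACV}, we use Picard iteration to parallelise a continuous process. That technique needs a Lipschitz bound, and we have none. Instead we choose adaptively which coordinates to watch. We test how strongly each coordinate responds to a uniform shift of the field, at every scale, and set aside those that respond too strongly. Two facts make this work: few coordinates are ever set aside, and the remaining ones cannot become sensitive suddenly. The first is a relative of the covariance decay in~\cite{Eldan20}. The second is the main new step. The use of a uniform field to control all the covariances of a ferromagnet at once is familiar, for example from Chatterjee~\cite{Chatterjee}.

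\subsection{Log-supermodular weights}

A function $W:\{-1,1\}^n\to[0,\infty)$, not identically zero, is \emph{log-supermodular} if
$$W(x\wedge x')\,W(x\vee x')\geq W(x)\,W(x')\quad\text{for all $x,x'$},$$
where $\wedge$ and $\vee$ are the coordinatewise minimum and maximum. For a \emph{field} $y\in\R^n$, put
$$Z(y)=\sum_x W(x)e^{\langle y,x\rangle},\qquad F(y)=\ln Z(y),\qquad \mu_y(x)=\frac{W(x)e^{\langle y,x\rangle}}{Z(y)}.$$
The distribution we wish to sample is $\mu_0$. The function $F$ is convex. Its gradient $m(y)\in[-1,1]^n$ is the mean of $\mu_y$, and $\partial_jm_i$ is the covariance of $x_i$ and $x_j$. The FKG inequality~\cite{FKG} says that increasing functions have non-negative covariance under a log-supermodular distribution. Hence
\begin{equation}\label{eq:fkg}
0\leq\partial_j m_i\leq1,
\end{equation}
and $m(y)\leq m(y')$ coordinatewise whenever $y\leq y'$.

Identify $A\subseteq E$ with the vector that is $1$ on~$A$ and $-1$ elsewhere. Since $\rk$ is submodular, the summand of~(\ref{eq:tutte}) is log-supermodular for $q\geq1$. So is the indicator function of the independent sets of a bipartite graph, once the spins on one side are reversed.

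\subsection{Standard definitions: oracles and parallel reductions}

A \emph{marginal oracle} for $W$ takes a rational field~$y$ and a tolerance $\delta>0$, and returns a vector $\hat m\in[-1,1]^n$ with $\|\hat m-m(y)\|_\infty\leq\delta$. Its errors may otherwise be arbitrary. A \emph{round} is a batch of queries that are submitted together.

An \emph{$\RNC$ sampler} takes an instance of size $N$ and an error bound~$\epsilon$, and outputs a sample within total variation distance $\epsilon$ of the target distribution. It uses $(N/\epsilon)^{O(1)}$ processors and parallel time $\log^{O(1)}(N/\epsilon)$. A sampling problem is \emph{$\RNC$-reducible} to approximating a function~$f$ if it has an $\RNC$ sampler that may also make unit-time calls to a randomised approximation scheme for~$f$, with relative error $(N/\epsilon)^{-O(1)}$.

\section{Sampling a log-supermodular distribution}

Our main result is the following.

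\begin{theorem}\label{thm:main}
Let $n\geq2$, $0<\epsilon\leq\frac12$ and $\ell=\lceil\ln(n/\epsilon)\rceil$. There is a randomised algorithm which, given $n$, $\epsilon$ and a marginal oracle for any log-supermodular~$W$, samples within total variation distance~$\epsilon$ of~$\mu_0$, and has the following properties.
\begin{enumerate}
\item It makes $(n/\epsilon)^{O(1)}$ queries, in $O(\ell^8)$ rounds.
\item Every query has tolerance $(n/\epsilon)^{-O(1)}$, and its field has $O(\ell)$-bit entries of absolute value $O(\ell^2)$.
\item The rest of the computation takes parallel time $\ell^{O(1)}$ on $(n/\epsilon)^{O(1)}$ processors.
\end{enumerate}
\end{theorem}

The proof has three parts:
\begin{enumerate}
\item the average sensitivity of the coordinates being watched decays with time (Lemma~\ref{lem:decay});
\item if all of them have low sensitivity, then this persists for a while (Lemma~\ref{lem:persist}); and
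\item while it persists, the process can be simulated in $O(\ell)$ rounds (Lemma~\ref{lem:block}).
\end{enumerate}
Throughout this section, $a$ is a sufficiently large integer constant, and
$$\Lambda=a\ell,\qquad r_0=2^{-\Lambda},\qquad \grid=\{r_0,2r_0,4r_0,\ldots,1,2\},\qquad \kappa=2^{27}\Lambda^3 .$$
Note that $|\grid|=\Lambda+2$, $n\leq e^\ell$ and $\epsilon\geq e^{-\ell}$. We write $\one_R$ for the indicator vector of a set $R\subseteq[n]$, and $|s|$ for the Euclidean norm of a vector~$s$.

\subsection{The observation process}

Let $B$ be a standard Brownian motion in $\R^n$. The \emph{process that observes $R$}, started from~$y$, is the solution of
\begin{equation}\label{eq:sde}
Y_0=y,\qquad dY_{t,i}=m_i(Y_t)\,dt+dB_{t,i}\quad(i\in R),\qquad dY_{t,i}=0\quad(i\notin R).
\end{equation}
The drift is bounded and Lipschitz, so there is a unique strong solution. Its generator is $\gen_R=\sum_{j\in R}(\frac12\partial_j^2+m_j\partial_j)$.

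\begin{lemma}\label{lem:gen}
Fix $s\in\R^n$, and write $F^s(y)=F(y+s)$ and $m^s(y)=m(y+s)$. Let $\phi_i=\sqrt{1-m_i^2}$. Then
\begin{enumerate}
\item[(a)] $\gen_R(F^s-F)=-\frac12\sum_{j\in R}(m^s_j-m_j)^2$;
\item[(b)] $\gen_R\,m_i^s=-\sum_{j\in R}(\partial_jm_i^s)(m_j^s-m_j)$;
\item[(c)] for each $x$, the function $y\mapsto\mu_y(x)$ is annihilated by $\gen_R$;
\item[(d)] $\gen_R\phi_i\leq0$, and $\gen_R\phi_i\leq-\frac12\phi_i$ if $i\in R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $x_j^2=1$, we have $\partial_j^2F=1-m_j^2$. So
$$\gen_RF^s=\sum_{j\in R}\bigl(\tfrac12-\tfrac12(m_j^s)^2+m_jm_j^s\bigr),$$
which gives~(a). Differentiating $\partial_j^2F=1-m_j^2$ gives $\partial_j^2m_i=-2m_j\partial_jm_i$, and (b) follows. For (c), note that $\partial_j\mu_y(x)=(x_j-m_j)\mu_y(x)$ and $\partial_j^2\mu_y(x)=-2m_j(x_j-m_j)\mu_y(x)$.

For (d), either $\phi_i$ vanishes identically or it is positive everywhere. In the second case, (b) with $s=0$ gives $\gen_Rm_i=0$, so $\gen_R\phi_i=-\frac12\phi_i^{-3}\sum_{j\in R}(\partial_jm_i)^2$. Now use $\partial_im_i=\phi_i^2$.
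\end{proof}

We measure the sensitivity of coordinate $i$ at scale $r$ by
$$w_i(y,R,r)=m_i(y+r\one_R)-m_i(y-r\one_R).$$
By (\ref{eq:fkg}), this quantity is increasing in $r$ and in~$R$, and lies between $0$ and $\min(2,2nr)$. If $z$ and $z'$ both lie in the box $[y-r\one_R,\,y+r\one_R]$, then
\begin{equation}\label{eq:box}
|m_i(z)-m_i(z')|\leq w_i(y,R,r).
\end{equation}
Apply Lemma~\ref{lem:gen}(b) with $s=r\one_R$ and with $s=-r\one_R$. The first right-hand side is non-positive and the second is non-negative, so
\begin{equation}\label{eq:super}
\gen_R\,w_i(\cdot,R,r)\leq0.
\end{equation}

We now allow the observed set to shrink at finitely many fixed times, in a way that may depend on the past. We write $R_t$ for the set in force just before time~$t$.

\begin{lemma}\label{lem:decay}
Suppose that initially $N$ coordinates are observed, and let $r>0$. For each $i$, the process $\one[i\in R_t]\,w_i(Y_t,R_t,r)$ is a non-negative supermartingale. Moreover, for $t>0$,
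$$\E\sum_{i\in R_t}w_i(Y_t,R_t,r)\leq\frac{16Nr}{t}.$$
\end{lemma}

\begin{proof}
The first claim follows from (\ref{eq:super}), since shrinking $R$ cannot increase $w_i$. For the second, define
$$\beta(y,R,r)=F(y+r\one_R)+F(y-r\one_R)-2F(y)=\int_0^r\sum_{i\in R}w_i(y,R,\rho)\,d\rho .$$
This is non-negative and increasing in $R$, and it is at most $r\sum_{i\in R}w_i(y,R,r)$. By Lemma~\ref{lem:gen}(a) and the Cauchy--Schwarz inequality,
$$\gen_R\beta\leq-\frac14\sum_{j\in R}w_j(y,R,r)^2\leq-\frac{\beta^2}{4Nr^2}.$$
Let $b(t)=\E\beta(Y_t,R_t,r)$. When the set shrinks, $b$ can only jump down. At other times, Jensen's inequality gives $b'\leq-b^2/(4Nr^2)$, so $(1/b)'\geq1/(4Nr^2)$ as long as $b>0$. Thus $b(t)\leq4Nr^2/t$. To finish, apply this bound at scale $2r$ and use $r\sum_{i\in R}w_i(y,R,r)\leq\beta(y,R,2r)$.
\end{proof}

\subsection{A two-replica inequality}

We need to know that a small sensitivity also has a small gradient. Write
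$$D_y(s)=F(y+s)-F(y)-\langle m(y),s\rangle .$$
This is a non-negative convex function of~$s$. The next proof uses the classical device of duplicated variables~\cite{Ginibre}. Its first step is a coefficientwise form of the FKG inequality, similar to that of Bj\"orner~\cite{Bjorner}.

\begin{lemma}\label{lem:replica}
Let $y^+\geq y^-$, fix $i$, and put $w(z)=m_i(y^++z)-m_i(y^-+z)$. Either $w$ vanishes identically, or it is positive and, for every $s\in\R^n$,
$$\langle\nabla w(0),s\rangle\leq w(0)\Bigl(\ln\frac{2}{w(0)}+D_{y^+}(s)+D_{y^-}(s)\Bigr).$$
\end{lemma}

\begin{proof}
Consider
\begin{align*}
G(z)&=Z(y^++z)\,Z(y^-+z)\,w(z)\\
&=\sum_{x,x'}W(x)W(x')\,(x_i-x_i')\,e^{\langle y^++z,x\rangle+\langle y^-+z,x'\rangle}.
\end{align*}
Write $x=u+d$ and $x'=u-d$. Here $u\in\{-1,0,1\}^n$, and $d$ is $\pm1$ where $u$ is zero and is zero elsewhere. Then
$$G(z)=\sum_u 2e^{\langle y^++y^-+2z,\,u\rangle}\sum_d W(u+d)W(u-d)\,e^{\langle y^+-y^-,\,d\rangle}\,d_i .$$
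For fixed $u$, the function $d\mapsto W(u+d)W(u-d)$ is log-supermodular and even. Unless it vanishes identically, the mean of $d_i$ under it is zero at zero field. By~(\ref{eq:fkg}), the mean is non-negative at the field $y^+-y^-\geq0$. So every inner sum is non-negative.

Thus $G$ is a non-negative combination of exponentials of linear functions, and is either identically zero or positive and log-convex. In the second case, $\ln G(s)\geq\ln G(0)+\langle\nabla\ln G(0),s\rangle$. This rearranges to
$$\frac{\langle\nabla w(0),s\rangle}{w(0)}\leq\ln\frac{w(s)}{w(0)}+D_{y^+}(s)+D_{y^-}(s),$$
and $w(s)\leq2$.
\end{proof}

\subsection{Tameness persists}

Let $L\geq1$. Call the pair $(y,R)$ \emph{$L$-tame} if
$$w_i(y,R,r)\leq Lr\quad\text{for all $i\in R$ and all $r\geq r_0$}.$$
For $r\geq2$ this inequality is automatic.

Tameness of $(y,R)$ does not bound the covariance at a shifted field $y\pm\rho\one_R$, since two nearby phases may coexist there. It does give the following bound on average over~$\rho$.

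\begin{lemma}\label{lem:average}
Let $(y,R)$ be $L$-tame, let $r\geq r_0$, and let $s$ be supported on~$R$. For either choice of sign,
$$\frac1r\int_r^{2r}D_{y\pm\rho\one_R}(s)\,d\rho\leq30\Lambda L\,|s|^2.$$
\end{lemma}

\begin{proof}
The two signs are symmetric, so take the plus sign. First suppose that $s$ is supported on $S\subseteq R$ and that $\|s\|_\infty\leq\delta$. Let $g_j(\rho)=m_j(y+\rho\one_R)$, which is an increasing function. With $y'=y+\rho\one_R$, convexity of $F$ and (\ref{eq:box}) give
$$D_{y'}(s)\leq\langle s,\,m(y'+s)-m(y')\rangle\leq\delta\sum_{j\in S}\bigl(g_j(\rho+\delta)-g_j(\rho-\delta)\bigr).$$
If $\delta>r$, each summand is at most $w_j(y,R,3\delta)\leq3L\delta$. If $\delta\leq r$, the average of a summand over $\rho\in[r,2r]$ is
$$\frac1r\Bigl(\int_{2r-\delta}^{2r+\delta}g_j-\int_{r-\delta}^{r+\delta}g_j\Bigr)\leq\frac{2\delta}{r}\bigl(g_j(3r)-g_j(0)\bigr)\leq6L\delta .$$
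In both cases the average of $D_{y'}(s)$ is at most $6L\delta^2|S|$.

Now let $s$ be general. Put $k=\lceil\frac12\log_2n\rceil+1\leq\Lambda$ and $\delta_p=2^p|s|/\sqrt n$. Partition $R$ into $S_0=\{j:|s_j|\leq\delta_0\}$ and the sets $S_p=\{j:\delta_{p-1}<|s_j|\leq\delta_p\}$ for $1\leq p<k$. Then $\sum_p\delta_p^2|S_p|\leq5|s|^2$. Let $s^{(p)}$ be the restriction of $s$ to $S_p$. By convexity, $D_{y'}(s)\leq\frac1k\sum_pD_{y'}(ks^{(p)})$. By the first case, the average of the right-hand side is at most $6Lk\sum_p\delta_p^2|S_p|\leq30Lk|s|^2$.
\end{proof}

\begin{lemma}\label{lem:persist}
Let $(y,R)$ be $L$-tame, and let $Y$ be the process that observes $R$, started from~$y$. With probability at least $1-r_0$, the pair $(Y_t,R)$ is $8L$-tame for every $t\leq1/(\kappa L)$.
\end{lemma}

\begin{proof}
For $i\in R$ and $r\in\grid$, define
$$h_{i,r}(z)=\frac1r\int_r^{2r}w_i(z,R,\rho)\,d\rho .$$
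Then $w_i(z,R,r)\leq h_{i,r}(z)\leq w_i(z,R,2r)$, so $h_{i,r}(y)\leq2Lr$. Let $\sigma$ be the first time at which some $h_{i,r}(Y_t)$ reaches $4Lr$. Every $\rho\in[r_0,2]$ satisfies $\rho\leq r\leq2\rho$ for some $r\in\grid$. Hence $(Y_t,R)$ is $8L$-tame for $t\leq\sigma$. It remains to show that $\sigma$ is unlikely to be small.

Let $(z,R)$ be $8L$-tame, and let $v$ be a unit vector supported on~$R$. Apply Lemma~\ref{lem:replica} with $y^\pm=z\pm\rho\one_R$ and $s=v/\sqrt L$, and average over $\rho\in[r,2r]$. In this range, $w=w_i(z,R,\rho)$ is at most $\bar w=16Lr$. Since $\bar w\geq16r_0$,
$$w\ln\frac2w=w\ln\frac{\bar w}{w}+w\ln\frac2{\bar w}\leq\bar w\,(1+\Lambda).$$
By Lemma~\ref{lem:average}, with $8L$ in place of $L$, each of the two terms $D_{y^\pm}(s)$ has average at most $240\Lambda$. Therefore
$$\langle\nabla h_{i,r}(z),v\rangle\leq\sqrt L\cdot16Lr\,(1+481\Lambda)\leq2^{13}\Lambda L^{3/2}r .$$

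By (\ref{eq:super}), $\gen_Rh_{i,r}\leq0$. It\^o's formula now shows that $h_{i,r}(Y_{t\wedge\sigma})-h_{i,r}(y)$ is bounded above by a continuous martingale that starts at zero and has quadratic variation at most $2^{26}\Lambda^2L^3r^2t$. By the exponential martingale inequality, the probability that this martingale reaches $2Lr$ by time $1/(\kappa L)$ is at most
$$\exp\Bigl(-\frac{(2Lr)^2\,\kappa L}{2^{27}\Lambda^2L^3r^2}\Bigr)=e^{-4\Lambda}.$$
There are at most $n(\Lambda+2)\leq e^{2\Lambda}$ pairs $(i,r)$, and $e^{-2\Lambda}\leq r_0$.
\end{proof}

\subsection{Simulating a block}

For now, we let the algorithm handle real numbers and query real fields, with answers accurate to within $r_0/16$. Rounding is dealt with in Section~\ref{sec:proof}.

\begin{lemma}\label{lem:block}
Let $(y,R)$ be $L$-tame, and suppose that $c=1/(\kappa L)$ is at least $2r_0$. Using $\Lambda$ rounds of $r_0^{-3}$ queries each, one can generate a field whose law is within total variation distance $5\sqrt{nr_0}$ of the law of $Y_c$ in~(\ref{eq:sde}).
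\end{lemma}

\begin{proof}
Let $c'=c-r_0$ and $K=r_0^{-3}$, and put $\theta=c'/K$ and $t_k=k\theta$. Generate the values $B_{t_0},\ldots,B_{t_K}$. All the fields below agree with $y$ outside~$R$. On $R$, set $X^{(0)}_k=y+B_{t_k}$, and for $0\leq p<\Lambda$ set
\begin{equation}\label{eq:picard}
X^{(p+1)}_k=y+B_{t_k}+\theta\sum_{j<k}\hat m\bigl(X^{(p)}_j\bigr)\qquad(0\leq k\leq K).
\end{equation}
Each value of $p$ takes one round. We allow an additional rounding error of up to $r_0$ in each coordinate of each $X_k^{(p)}$. The output is $X_K^{(\Lambda)}+\sqrt{r_0}\,\xi$, where $\xi$ is a fresh standard Gaussian vector on~$R$.

Let $Y$ solve (\ref{eq:sde}) with the same Brownian motion. Consider the event that
\begin{itemize}
\item $(Y_t,R)$ is $8L$-tame for all $t\leq c'$, and
\item $\|Y_t-Y_{t_j}\|_\infty\leq r_0$ for all $j<K$ and $t\in[t_j,t_{j+1}]$.
\end{itemize}
The first condition fails with probability at most $r_0$, by Lemma~\ref{lem:persist}. Since $\theta\leq r_0^3$ and the drift is at most~$1$, the second fails with probability at most $2nK\exp(-1/(8r_0))\leq r_0$.

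Suppose that both conditions hold, and let $e_p=\max_k\|X_k^{(p)}-Y_{t_k}\|_\infty$. For $t\in[t_j,t_{j+1}]$, the field $X_j^{(p)}$ is within $e_p+r_0$ of $Y_t$. So (\ref{eq:box}) and the tameness of $(Y_t,R)$ give
$$\bigl|m_i(X_j^{(p)})-m_i(Y_t)\bigr|\leq8L(e_p+r_0)\qquad(i\in R).$$
Comparing (\ref{eq:picard}) with the integral form of (\ref{eq:sde}), we get
$$e_{p+1}\leq c\bigl(8L(e_p+r_0)+r_0\bigr)+r_0\leq\tfrac12e_p+2r_0 .$$
As $e_0\leq1$, it follows that $e_\Lambda\leq5r_0$.

Finally, condition on everything up to time~$c'$. By Girsanov's theorem and Pinsker's inequality, $Y_c$ is within total variation distance $\frac12\sqrt{nr_0}$ of $Y_{c'}+\sqrt{r_0}\,\xi$. On the event above, this Gaussian is within distance $5r_0\sqrt n/(2\sqrt{r_0})$ of the output. The total distance is at most $3\sqrt{nr_0}+2r_0\leq5\sqrt{nr_0}$.
\end{proof}

\subsection{The algorithm}

Let $T=8\ell$, and let $J$ be the least integer with $2^J\geq nT$. Put
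$$M=512(\Lambda+2)(J+1),\qquad P=\lceil\log_2(8n/\epsilon)\rceil,\qquad L_j=Mn2^{-j}.$$
Then $J$ and $P$ are $O(\ell)$. For $0\leq j\leq J$ we have $L_j\geq M/(2T)\geq1$. Also $1/(\kappa L_j)\geq2r_0$, because $a$ is large.

The algorithm keeps a field $y$, initially zero, and a set $U$ of \emph{unfinished} coordinates, initially $[n]$. It runs for $P$ \emph{epochs}. An epoch begins by setting $R=U$, and consists of \emph{phases} $j=0,\ldots,J$. In phase~$j$, the following two steps are repeated $\kappa M$ times.
\begin{description}
\item[Test] In one round, estimate $w_i(y,R,r)$ for all $i\in R$ and $r\in\grid$. Remove from $R$ every $i$ whose estimate exceeds $L_jr/4$ for some~$r$.
\item[Block] Replace $y$ by the output of Lemma~\ref{lem:block}, applied to $(y,R)$ with $L=L_j$.
\end{description}
At the end of the epoch, the coordinates still in $R$ are removed from~$U$. After the last epoch, the algorithm queries the oracle at $y$ and outputs the signs of the coordinates of~$\hat m(y)$.

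The estimates in a test are accurate to within $r_0/8\leq L_jr/8$. So a coordinate that survives has $w_i(y,R,r)\leq3L_jr/8$ for every $r\in\grid$, and this remains true after $R$ shrinks. By monotonicity in~$r$, the pair $(y,R)$ is $L_j$-tame when the block begins, as Lemma~\ref{lem:block} requires.

Call a run \emph{ideal} if in each block, conditionally on all that has gone before, the new field has exactly the law of~$Y_c$. By filling in the path within each block, we may regard an ideal run as an observation process in continuous time. Phase $j$ then lasts for time $\kappa M/(\kappa L_j)=2^j/n$, and an epoch lasts for time between $T$ and~$4T$.

\begin{lemma}\label{lem:few}
In an ideal run, if an epoch begins with $N$ unfinished coordinates, then the conditional expectation of the number unfinished at its end is at most~$N/2$.
\end{lemma}

\begin{proof}
Fix $j$ and $r\in\grid$. At the start of phase $j$,
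$$\E\sum_{i\in R}w_i(y,R,r)\leq32Nnr2^{-j}=\frac{32NL_jr}{M}.$$
For $j=0$ this follows from $w_i\leq2nr$. For $j\geq1$ it follows from Lemma~\ref{lem:decay}, because the epoch has already lasted for time at least $2^{j-1}/n$.

If $i$ is removed in phase $j$ on account of the scale $r$, then the supermartingale of Lemma~\ref{lem:decay} exceeds $L_jr/8$ at that test. By the maximal inequality for non-negative supermartingales, the expected number of such $i$ is at most $256N/M$. Summing over the $(\Lambda+2)(J+1)$ pairs $(r,j)$ gives $N/2$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First consider an ideal run, and let $Y$ be its final field. Draw $X$ from $\mu_Y$. By Lemma~\ref{lem:gen}(c), $\mu_{Y_t}(x)$ is a bounded martingale for every~$x$, so $X$ has law~$\mu_0$. We show that the output usually equals~$X$.

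By Lemma~\ref{lem:few}, some coordinate remains unfinished with probability at most $n2^{-P}\leq\epsilon/8$. Let $\tau_i(t)$ be the total time for which $i$ has been observed by time~$t$. By Lemma~\ref{lem:gen}(d), $e^{\tau_i(t)/2}\phi_i(Y_t)$ is a supermartingale. A finished coordinate has been observed for time at least $T$, so
$$\E\bigl[\phi_i(Y)\,\one[\text{$i$ is finished}]\bigr]\leq e^{-T/2}.$$
Given the run, the probability that $X_i$ differs from the $i$th output sign is at most $\phi_i(Y)$. Indeed, if $|m_i(Y)|>\frac1{16}$ then the output sign is that of $m_i(Y)$, and the probability is $(1-|m_i(Y)|)/2\leq\phi_i(Y)$. Otherwise it is at most $\frac{17}{32}\leq\phi_i(Y)$. Thus the output differs from $X$ with probability at most $\epsilon/8+ne^{-T/2}\leq\epsilon/4$.

The number of blocks is $P(J+1)\kappa M=O(a^4\ell^7)$. By Lemma~\ref{lem:block}, applied one block at a time, the actual run can be coupled with an ideal run so that they disagree with probability $O(a^4\ell^7)\sqrt{nr_0}$. This is at most $\epsilon/4$ when $a$ is large. Each test and block together take $\Lambda+1$ rounds, so there are $O(\ell^8)$ rounds in all. The number of queries is $(n/\epsilon)^{O(1)}$.

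Each coordinate of a queried field is made up of drift terms, Brownian increments, rounding errors and, in a test, a shift of at most~$2$. The drift and the Brownian increments accumulate over a total time of at most $4PT=O(\ell^2)$. So, except with probability $\epsilon/4$, all queried coordinates are $O(\ell^2)$ in absolute value. If this bound is exceeded, the algorithm stops with an arbitrary output.

It remains to deal with precision. A Gaussian variable can be generated to within $r_0^6$ from $O(\Lambda)$ random bits, in time $\ell^{O(1)}$, with failure probability at most~$r_0^6$. The total failure probability is at most $\epsilon/4$. The algorithm stores every field to within $r_0^2$, which is covered by the rounding error allowed in Lemma~\ref{lem:block}. It makes its queries at the stored fields with tolerance $r_0/32$. By (\ref{eq:fkg}), this answers the intended query to within $r_0/32+nr_0^2\leq r_0/16$. Rounding errors do not accumulate from block to block, since the real field used in the analysis is defined afresh in each block, as the computed vector $X_K^{(\Lambda)}$ plus an exact Gaussian.

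The sums in (\ref{eq:picard}) are prefix sums of $O(\ell)$-bit numbers, so each round needs parallel time $\ell^{O(1)}$. The four error terms add up to at most~$\epsilon$.
\end{proof}

\section{The Tutte polynomial and the weight enumerator}\label{sec:matroid}

For the random-cluster distribution with $q\geq1$, applying a field $y$ amounts to replacing each $\gamma_e$ by $\gamma_ee^{2y_e}$. Let $\boldgamma$ denote the resulting weights, and let $\boldgamma^{(e)}$ be obtained from $\boldgamma$ by doubling the weight of~$e$. Then
\begin{equation}\label{eq:ratio}
\frac{1+m_e(y)}2=\Pr(e\in A)=\frac{\Zt(\matroid;q,\boldgamma^{(e)})}{\Zt(\matroid;q,\boldgamma)}-1 .
\end{equation}
So a query with tolerance $\delta$ can be answered by $n+1$ simultaneous evaluations of~(\ref{eq:tutte}), each with relative error $\delta/20$. For a randomised approximation scheme, we take the median of $O(\ell)$ simultaneous calls, which makes all the answers accurate with probability at least $1-\epsilon/2$. Thus Theorem~\ref{thm:main} gives, for every matroid and every $q\geq1$, a parallel reduction from sampling to approximating the multivariate Tutte polynomial.

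For binary matroids, a single point of the Tutte plane is enough. The following problem was studied in~\cite{GJ}.
\begin{description}
\item[Problem] $\binTutte(q,\gamma)$.
\item[Instance] A binary matroid $\matroid$, presented by a matrix over $\gftwo$.
\item[Output] The value of (\ref{eq:tutte}) when every weight equals $\gamma$.
\end{description}

\begin{corollary}\label{cor:tutte}
Fix rationals $q\geq1$ and $\gamma>0$. Sampling from the random-cluster distribution with parameters $q$ and $\gamma$ on a binary matroid is $\RNC$-reducible to approximating $\binTutte(q,\gamma)$.
\end{corollary}

\begin{proof}
We have to implement the weights that occur in (\ref{eq:ratio}). By Theorem~\ref{thm:main}, they lie between $e^{-O(\ell^2)}$ and $e^{O(\ell^2)}$. It suffices to implement each with relative error $(n/\epsilon)^{-O(1)}$, since multiplying every weight by a factor between $e^{-\eta}$ and $e^\eta$ multiplies (\ref{eq:tutte}) by a factor between $e^{-n\eta}$ and $e^{n\eta}$.

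We use Lemmas 4 and 5 of~\cite{GJ}. An element of weight $\gamma'$ can be replaced by two elements in parallel, of weights $\gamma_1$ and $\gamma_2$, if $1+\gamma'=(1+\gamma_1)(1+\gamma_2)$. This duplicates a column and leaves $\Zt$ unchanged. The element can instead be replaced by two elements in series, if $1+q/\gamma'=(1+q/\gamma_1)(1+q/\gamma_2)$. This adds a row and a column, and multiplies $\Zt$ by $1+\gamma_1/q+\gamma_2/q$.

Let $b=1+q/\gamma$. Then $j$ elements of weight $\gamma$ in series implement the weight $q/(b^j-1)$. Put $\lambda_j=\ln(1+q/(b^j-1))$. These numbers decay geometrically, and $1\leq\lambda_j/\lambda_{j+1}\leq b+1$. Given a target weight $\gamma^*$, expand $\ln(1+\gamma^*)$ greedily as a sum of the $\lambda_j$, stopping at a suitable $j=O(\ell^2)$. The expansion uses $\lambda_1$ at most $O(\ell^2)$ times, and each other $\lambda_j$ a bounded number of times. Its error is less than the last $\lambda_j$, and so can be made small enough. Putting the corresponding series gadgets in parallel implements $\gamma^*$ to the required accuracy with $O(\ell^4)$ elements.

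Each gadget is found in time $\ell^{O(1)}$, and the gadgets for different elements are built simultaneously. The product of the series factors is computable in $\NC$.
\end{proof}

For a linear code $C\subseteq\gftwo^n$, the \emph{weight enumerator} at $\lambda$ is $\sum_{z\in C}\lambda^{\|z\|}$, where $\|z\|$ is the Hamming weight of~$z$. Let $\WE(\lambda)$ be the problem of evaluating it, given a generating matrix with independent rows. Goldberg and Jerrum~\cite{GJ} showed that approximating it is $\BIS$-hard for $0<\lambda<1$.

\begin{corollary}\label{cor:we}
Fix a rational $\lambda\in(0,1)$. Sampling a codeword $z$ of a binary linear code with probability proportional to $\lambda^{\|z\|}$ is $\RNC$-reducible to approximating $\WE(\lambda)$.
\end{corollary}

\begin{proof}
Let $\gamma=1/\lambda-1$, let the generating matrix have $k$ rows, and let $\matroid$ be its matroid. Give weight $\gamma^{|A|}$ to each pair $(z,A)$ in which $z$ is a codeword that vanishes on~$A$. Summing over $A$ gives $\lambda^{\|z\|-n}$. Summing over $z$ gives $2^{k-\rk(A)}\gamma^{|A|}$. Comparing the two totals yields Greene's identity~\cite{Greene}, which says that the weight enumerator equals $\lambda^n2^k\,\Zt(\matroid;2,\gamma)$.

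The extensions in the proof of Corollary~\ref{cor:tutte} keep the rows of the matrix independent. So an oracle for $\WE(\lambda)$ lets us sample $A$ from the random-cluster distribution with $q=2$. We then choose $z$ uniformly among the codewords that vanish on~$A$. This needs only a basis for a null space over $\gftwo$, which can be found in $\NC$~\cite{BGH,Mulmuley}.
\end{proof}

\section{The planar Ising model}\label{sec:planar}

We finish with a case in which no oracle is needed.
\begin{description}
\item[Problem] $\textsc{PlanarIsingSample}$.
\item[Instance] A planar graph $G=(V,E)$, with a positive rational weight $\gamma_e$ on each edge.
\item[Output] A configuration $\sigma\in\{0,1\}^V$, drawn with probability proportional to the product of $1+\gamma_e$ over the monochromatic edges~$e$.
\end{description}

\begin{corollary}\label{cor:planar}
$\textsc{PlanarIsingSample}$ has an $\RNC$ sampler.
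\end{corollary}

\begin{proof}
Let $\matroid$ be the cycle matroid of $G$. For any positive weights, the Ising partition function equals $2^{|V|}\Zt(\matroid;2,\boldgamma)$. By Fisher's construction~\cite{Fisher}, it is an explicit multiple of the weighted sum over the perfect matchings of a planar graph obtained from $G$ by local replacements. That sum is a Pfaffian, and it can be computed in $\NC$~\cite{Vazirani,MSV}. After replacing the factors $e^{2y_e}$ by rational approximations, (\ref{eq:ratio}) therefore provides a marginal oracle in $\NC$.

By Theorem~\ref{thm:main}, we can sample an edge set $A$ from the random-cluster distribution with $q=2$ in $\RNC$. Find the connected components of $(V,A)$ in parallel, and give each an independent uniformly random spin. By the Edwards--Sokal coupling~\cite{ES}, this step maps the random-cluster distribution to the Ising distribution, and it cannot increase total variation distance.
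\end{proof}

\begin{thebibliography}{99}

\bibitem{Autospec} N.~Anari, C.~Baronio, C.~Chen, A.~Haqi, F.~Koehler, A.~Li and T.-D.~Vuong. Parallel sampling via autospeculation. Preprint, 2025.

\bibitem{ACV} N.~Anari, S.~Chewi and T.-D.~Vuong. Fast parallel sampling under isoperimetry. In \emph{Proc.\ COLT}, 2024.

\bibitem{AGR} N.~Anari, R.~Gao and A.~Rubinstein. Parallel sampling via counting. In \emph{Proc.\ STOC}, 2024.

\bibitem{AHLVXY} N.~Anari, Y.~Huang, T.~Liu, T.-D.~Vuong, B.~Xu and K.~Yu. Parallel discrete sampling via continuous walks. In \emph{Proc.\ STOC}, 2023.

\bibitem{Bjorner} A.~Bj\"orner. A $q$-analogue of the FKG inequality and some applications. \emph{Combinatorica} 31 (2011).

\bibitem{BGH} A.~Borodin, J.~von zur Gathen and J.~Hopcroft. Fast parallel matrix and GCD computations. \emph{Information and Control} 52 (1982).

\bibitem{Chatterjee} S.~Chatterjee. Absence of replica symmetry breaking in the random field Ising model. \emph{Comm.\ Math.\ Phys.} 337 (2015).

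\bibitem{CGZZ} X.~Chen, H.~Guo, X.~Zhang and Z.~Zou. Efficient parallel Ising samplers via localization schemes. In \emph{Proc.\ RANDOM}, 2025.

\bibitem{ES} R.~G.~Edwards and A.~D.~Sokal. Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm. \emph{Phys.\ Rev.\ D} 38 (1988).

\bibitem{EMS} A.~El Alaoui, A.~Montanari and M.~Sellke. Sampling from the Sherrington--Kirkpatrick Gibbs measure via algorithmic stochastic localization. In \emph{Proc.\ FOCS}, 2022.

\bibitem{Eldan} R.~Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom.\ Funct.\ Anal.} 23 (2013).

\bibitem{Eldan20} R.~Eldan. Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. \emph{Probab.\ Theory Related Fields} 176 (2020).

\bibitem{Fisher} M.~E.~Fisher. On the dimer solution of planar Ising models. \emph{J.\ Math.\ Phys.} 7 (1966).

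\bibitem{FKG} C.~M.~Fortuin, P.~W.~Kasteleyn and J.~Ginibre. Correlation inequalities on some partially ordered sets. \emph{Comm.\ Math.\ Phys.} 22 (1971).

\bibitem{Ginibre} J.~Ginibre. General formulation of Griffiths' inequalities. \emph{Comm.\ Math.\ Phys.} 16 (1970).

\bibitem{GJPotts} L.~A.~Goldberg and M.~Jerrum. Approximating the partition function of the ferromagnetic Potts model. \emph{J.\ ACM} 59 (2012).

\bibitem{GJ} L.~A.~Goldberg and M.~Jerrum. Approximating the Tutte polynomial of a binary matroid and other related combinatorial polynomials. \emph{J.\ Comput.\ System Sci.} 79 (2013).

\bibitem{Greene} C.~Greene. Weight enumeration and the geometry of linear codes. \emph{Stud.\ Appl.\ Math.} 55 (1976).

\bibitem{HKLYZ} D.~G.~Harris, V.~Kolmogorov, H.~Liu, Y.~Yin and Y.~Zhang. Near-optimal parallel approximate counting via sampling. arXiv:2604.01263, 2026.

\bibitem{JS93} M.~Jerrum and A.~Sinclair. Polynomial-time approximation algorithms for the Ising model. \emph{SIAM J.\ Comput.} 22 (1993).

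\bibitem{JVV} M.~Jerrum, L.~G.~Valiant and V.~V.~Vazirani. Random generation of combinatorial structures from a uniform distribution. \emph{Theoret.\ Comput.\ Sci.} 43 (1986).

\bibitem{LiuYin} J.~Liu and Y.~Yin. Approximating \#BIS in $\exp(\widetilde O(n^{1/3}))$ time. arXiv:2611.06657, 2026.

\bibitem{MSV} M.~Mahajan, P.~R.~Subramanya and V.~Vinay. The combinatorial approach yields an NC algorithm for computing Pfaffians. \emph{Discrete Appl.\ Math.} 143 (2004).

\bibitem{Mulmuley} K.~Mulmuley. A fast parallel algorithm to compute the rank of a matrix over an arbitrary field. \emph{Combinatorica} 7 (1987).

\bibitem{Sokal} A.~D.~Sokal. The multivariate Tutte polynomial (alias Potts model) for graphs and matroids. In \emph{Surveys in Combinatorics 2005}, Cambridge University Press.

\bibitem{Vazirani} V.~V.~Vazirani. NC algorithms for computing the number of perfect matchings in $K_{3,3}$-free graphs and related problems. \emph{Inform.\ and Comput.} 80 (1989).

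\end{thebibliography}

\end{document}
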